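\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[theorem]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\let\le=\leqslant
\let\ge=\geqslant
\newcommand{\cnd}{\mskip 2mu | \mskip 2mu}
\DeclareMathOperator{\KP}{\mathrm{K}}

\title{Kolmogorov--Loveland randomness, Martin-L\"of randomness,\\ and incompressibility: a separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For finite automata, a sequence is incompressible if and only if no gambler wins against it: both properties are equivalent to normality. Muchnik, Semenov and Uspensky~\cite{msu} asked whether the same is true for arbitrary algorithms if the gambler may choose adaptively the order in which the bits are revealed. In other words, is every Kolmogorov--Loveland random sequence Martin-L\"of random? We show that the answer is negative, even if the gambler may use random bits.

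Then we determine how large the gap is. Let $h$ be a non-decreasing function. The prefixes of every Kolmogorov--Loveland random sequence have prefix complexity at least $n-h(n)-O(1)$ if and only if $h$ has a computable non-decreasing unbounded lower bound. In particular, the bound $n-o(n)$ of Merkle, Miller, Nies, Reimann and Stephan~\cite{mmnrs} can be replaced by $n-g(n)$ for every computable non-decreasing unbounded~$g$.

Finally, we show that Wall's theorem, which holds for normal and for Martin-L\"of random numbers, fails here: there is a Kolmogorov--Loveland random real $x$ such that $x/3$ is not Kolmogorov--Loveland random.
\end{abstract}

\tableofcontents

\section{Introduction}

Suppose that the prefixes of a bit sequence can be compressed. Can one then make money by betting on its bits? For finite automata the answer is yes. The sequences that no automaton compresses and the sequences against which no automaton wins are the same, namely, the normal ones. This theory goes back to Agafonov~\cite{agafonov} and to Schnorr and Stimm~\cite{schnorr-stimm}. Kozachinskiy and Shen~\cite{ks} rebuilt it around the notion of automatic Kolmogorov complexity, as a small-scale copy of the theory of algorithmic randomness. In this paper we consider the same question at full scale, where arbitrary algorithms are allowed on both sides.

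The incompressible sequences are now the \emph{Martin-L\"of random} ones. By the Schnorr--Levin theorem, a sequence $a_0a_1\ldots$ is Martin-L\"of random if and only if
\[
\KP(a_0\ldots a_{n-1})\ge n-O(1),
\]
where $\KP$ is the prefix complexity (see~\cite{dh,suv}). These sequences can also be described by lower semicomputable martingales, but such a martingale does not give an algorithm for making bets. Algorithms that bet on the bits from left to right are known to be too weak: they may all fail on a highly compressible sequence.

Kolmogorov~\cite{kolmogorov} and Loveland~\cite{loveland} suggested, for selection rules, that the algorithm should decide which bit to look at next. A sequence is called \emph{Kolmogorov--Loveland random} if no betting algorithm with this freedom wins against it. Every Martin-L\"of random sequence has this property. Muchnik, Semenov and Uspensky~\cite{msu} asked in 1998 whether the converse is true, and this became one of the main open problems of the field~\cite{ambos-kucera,miller-nies,mmnrs,dh}. Our main result is that \emph{the converse is false}. We know of no earlier solution.

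In Section~\ref{sec:games} we define the game. In Section~\ref{sec:unread} we study the positions that a strategy never reads, and prove a dichotomy (Theorem~\ref{th:dichotomy}) that allows us to deal with adaptive strategies. Section~\ref{sec:main} contains the construction of a Kolmogorov--Loveland random sequence that is not Martin-L\"of random (Theorem~\ref{th:main}). This sequence also defeats all randomized strategies.

In Section~\ref{sec:wall} we use the same sequence to show that Kolmogorov--Loveland randomness of a real number can be destroyed by division by~$3$ (Theorem~\ref{th:wall}). It follows that, unlike normality and Martin-L\"of randomness, this notion is not determined by the complexities of the prefixes.

In Section~\ref{sec:gap} we prove that, nevertheless, Kolmogorov--Loveland random sequences are almost incompressible: the number of bits that can be saved grows more slowly than every computable non-decreasing unbounded function (Theorem~\ref{th:lower}). Together with Theorem~\ref{th:main} this describes exactly the lower bounds for complexity that they all satisfy (Theorem~\ref{th:exact}).

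Finally, in Section~\ref{sec:discussion} we compare these results with earlier work and say where the borrowed ideas come from.

\section{Non-monotonic games}\label{sec:games}

\subsection{Strategies}

\begin{definition}
A \emph{strategy} is an algorithm that plays against a sequence $\alpha=a_0a_1\ldots$, starting with capital~$1$. From time to time it makes a \emph{move}: it names a position $i$ that was not named before, a guess for $a_i$, and a rational stake between $0$ and its current capital. Then it \emph{reads} $a_i$. The stake is added to the capital if the guess is correct, and is subtracted otherwise. The strategy \emph{wins} against $\alpha$ if its capital is unbounded. A sequence is \emph{Kolmogorov--Loveland random} if no strategy wins against it.
\end{definition}

A strategy may compute forever without making the next move. (One gets the same class of sequences if this is prohibited, see~\cite{mmnrs}.) An algorithm that attempts an illegal move is stopped, so every program defines a strategy. A \emph{randomized} strategy also has access to a private sequence $\omega$ of independent fair bits. Ordinary strategies are the ones that ignore~$\omega$.

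We use two standard tricks. First, the capital can be divided into \emph{accounts}. Let $D$ be a finite set of unread positions, and let $W$ be a set that contains a fraction $\rho>0$ of all assignments of bits to these positions. To \emph{bet an account on $W$} means to read the positions of $D$ in increasing order, choosing the stakes so that the account remains proportional to the conditional probability of $W$. If the restriction $\alpha|_D$ belongs to $W$, the account is multiplied by $1/\rho$. For empty $W$ we read $D$ with zero stakes.

Second, winnings can be saved.

\begin{proposition}\label{prop:savings}
For every randomized strategy $S$ there is another one whose capital tends to infinity whenever the capital of $S$ is unbounded.
\end{proposition}

\begin{proof}
For each $k\ge1$ open an account of size $2^{-k}$. It copies the moves of $S$, with stakes multiplied by $2^{-k}$, until the capital of $S$ reaches $2^k$, and then it is frozen. At each moment only finitely many accounts are frozen, so the total stake is a rational number that can be computed. Each frozen account contains at least~$1$.
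\end{proof}

\subsection{Time and histories}

Time is measured in steps of computation, with at most one move per step. Slowing a strategy down, we may assume that during the first $t$ steps it uses only positions smaller than $t$, both in $\alpha$ and in $\omega$. We denote the capital after $t$ steps by $d(t)$.

All events below are Borel sets of pairs $(\alpha,\omega)$, and $\lambda$ is the uniform measure on these pairs. A \emph{cylinder} is an event that fixes finitely many bits of $\alpha$ and $\omega$. Its \emph{domain} is the set of positions fixed in~$\alpha$.

The \emph{history} at time $t$ consists of the first $t$ bits of $\omega$ and of the positions and values of the bits of $\alpha$ read during the first $t$ steps. The pairs $(\alpha,\omega)$ that produce a given history form a cylinder. The game is fair under $\lambda$, so
\begin{equation}\label{eq:fair}
\int d(t')\,w\,d\lambda=\int d(t)\,w\,d\lambda
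\end{equation}
whenever $t'\ge t$ and $w$ is a function of the history at time~$t$.

\section{Positions that are never read}\label{sec:unread}

\subsection{Arrays}

Fix a randomized strategy. For a finite set $J$ of positions, let $E(J)$ be the event ``some position in $J$ is never read''. Let $E(J,t)$ be the event ``some position in $J$ is not read during the first $t$ steps''. The event $E(J,t)$ is a finite union of cylinders that can be computed from $J$ and $t$. It decreases to $E(J)$ as $t\to\infty$. Note also that $E(J\cup J')=E(J)\cup E(J')$.

\begin{definition}
An \emph{array} is a computable sequence $J_0,J_1,\ldots$ of non-empty finite sets of positions, given as explicit lists, such that $\min J_i>i$ for all $i$. The \emph{skipping probability} of the strategy is
\[
\beta=\sup\ \liminf_{i\to\infty}\lambda(E(J_i)),
\]
where the supremum is taken over all arrays.
\end{definition}

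A computable subsequence of an array is an array, and so is the termwise union of two arrays.

\begin{proposition}\label{prop:thinning}
Let $q>\beta$ be a rational number. Every array has a computable subsequence $J'_0,J'_1,\ldots$ such that $\lambda(E(J'_i,s_i))<q$ for all $i$, for some computable sequence $s_0,s_1,\ldots$
\end{proposition}

\begin{proof}
By the definition of $\beta$, infinitely many terms $J$ of the array satisfy $\lambda(E(J))<q$. These are exactly the terms with $\lambda(E(J,s))<q$ for some $s$. So we can search for such a pair $J,s$, then for another pair with a later term, and so on.
\end{proof}

\subsection{A dichotomy}

Consider first a strategy that reads the same set of positions for all $\alpha$ and $\omega$. Then $\beta$ is $1$ or $0$: either some array has an unread position in each of its terms, or every array has infinitely many terms that are read completely. In general $\beta$ can lie strictly between $0$ and $1$. The next result says that even then the choice between these two cases is made once for the entire game, and not separately for each term.

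\begin{theorem}\label{th:dichotomy}
For every randomized strategy there is an event $G$ with $\lambda(G)=\beta$ and the following property: for every $\delta>0$ there is an array $J_0,J_1,\ldots$ such that
\[
\lambda(G\setminus E(J_i))\le\delta\quad\text{for all $i$.}
\]
\end{theorem}

\begin{proof}
The idea is that in an almost optimal array the events $E(J_i)$ cannot vary much. Otherwise we could join the terms in pairs and get an array that is better than optimal. Here are the details.

Call an event $A$ \emph{$\delta$-admissible} if there is an array with $\lambda(A\setminus E(J_i))\le\delta$ for all $i$. Such an event has measure at most $\beta+\delta$. Taking termwise unions, we see that the union of a $\delta$-admissible event and a $\delta'$-admissible event is $(\delta+\delta')$-admissible.

\begin{lemma}\label{lem:admissible}
For every rational $\eta>0$ there is a $6\eta$-admissible event of measure greater than $\beta-\eta$.
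\end{lemma}

\begin{proof}
Take an array such that the events $E_i=E(J_i)$ all have measure greater than $\beta-\eta$. Passing to a subsequence by Proposition~\ref{prop:thinning}, we may assume that there is a computable sequence of finite unions of cylinders $C_i\supset E_i$ with $\lambda(C_i)<\beta+\eta$. Then $\lambda(C_i\setminus E_i)<2\eta$.

Say that $j$ is a \emph{partner} of $i$ if $j>i$ and $\lambda(C_i\setminus C_j)>4\eta$. This relation is decidable. If $j$ is a partner of $i$, then $\lambda(E_i\setminus E_j)\ge\lambda(E_i\setminus C_j)>2\eta$, and therefore
\[
\lambda(E(J_i\cup J_j))=\lambda(E_j)+\lambda(E_i\setminus E_j)>\beta+\eta.
\]
If every $i$ had a partner, we could compute the least one, $j(i)$. The array $J_i\cup J_{j(i)}$ would then contradict the definition of $\beta$. So some $i$ has no partner. For this $i$ and all $j>i$ we have
\[
\lambda(C_i\setminus E_j)\le\lambda(C_i\setminus C_j)+\lambda(C_j\setminus E_j)\le6\eta,
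\]
and $C_i$ is the required event.
\end{proof}

By the lemma, for each $k$ there is a $2^{-k}$-admissible event $A_k$ with $\lambda(A_k)\ge\beta-2^{-k}$. The union $A_k\cup A_l$ has measure at most $\beta+2^{-k}+2^{-l}$, so
\[
\lambda(A_k\mathbin\triangle A_l)=2\lambda(A_k\cup A_l)-\lambda(A_k)-\lambda(A_l)\le3(2^{-k}+2^{-l}).
\]
The space of events with the distance $\lambda(A\mathbin\triangle A')$ is complete. So there is an event $G$ with $\lambda(G\mathbin\triangle A_k)\le3\cdot2^{-k}$ for all $k$. It has measure $\beta$ and is $4\cdot2^{-k}$-admissible for every~$k$.
\end{proof}

\section{A compressible sequence against which no strategy wins}\label{sec:main}

\subsection{Checksums}

We need a way to make a long interval of bits compressible that cannot be noticed unless a large part of the interval is read.

\begin{definition}
Let $c\ge4$ and $n=3^c$. A \emph{checksum of order $c$} is given by \emph{cut points} $b_0<b_1<\ldots<b_n$. Its \emph{zone} is the interval of positions $(b_0,b_n]$, and its \emph{pieces} are the intervals $P_u=(b_u,b_{u+1}]$ for $0\le u<n$. Its value on $\alpha$ is
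\[
H(\alpha)=\sum_{u=0}^{n-1}\Bigl(\sum_{i\in P_u}(-1)^ia_i\Bigr)\vec u\ \in\ \mathbb F_3^c,
\]
where $\vec u$ is the vector of the $c$ ternary digits of $u$. A set $D$ of positions is \emph{blind} for $H$ if at most half of the pieces are subsets of~$D$.
\end{definition}

Subsets of blind sets are blind, and the zone itself is not blind. We use the modulus $3$ and alternating signs for the sake of Section~\ref{sec:wall}.

\begin{proposition}\label{prop:checksum}
Let $H$ be a checksum of order $c$, and let $v\in\mathbb F_3^c$. Then $0<\lambda(H=v)\le2^{-c}$. If the domain of a cylinder $Q$ is blind for $H$, then
\[
\lambda(H=v\cnd Q)\le(1+2^{-c})\,\lambda(H=v).
\]
\end{proposition}

\begin{proof}
Let $\zeta$ be a primitive cube root of unity, and let $\xi\in\mathbb F_3^c$ be non-zero. There are $2n/3$ indices $u$ with $\xi\cdot\vec u\ne0$. For at least $2n/3-n/2=n/6$ of them the piece $P_u$ has a position outside the domain of $Q$. Given $Q$, the bits outside the domain are independent and fair. So the conditional expectation of $\zeta^{\xi\cdot H}$ is a product of factors of modulus at most $1$, and at least $n/6$ of these factors have modulus $|1+\zeta^{\pm1}|/2=1/2$. By Fourier inversion,
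\[
\bigl|\,3^c\lambda(H=v\cnd Q)-1\,\bigr|\le\theta,\qquad\text{where }\theta=3^c\,2^{-3^c/6}.
\]
For $c\ge4$ we have $\theta\le2^{-c}/3$. Taking the whole space as $Q$ gives the first claim. The second one follows because $(1+\theta)/(1-\theta)\le1+3\theta$.
\end{proof}

\subsection{The statement and the idea of the proof}

Let us call a non-decreasing function $h\colon\mathbb N\to\mathbb N$ \emph{slow} if there is no computable non-decreasing unbounded function $g\colon\mathbb N\to\mathbb N$ with $g\le h$. For example, the zero function is slow.

\begin{theorem}\label{th:main}
For every slow function $h$ there is a sequence $\alpha=a_0a_1\ldots$ such that
\begin{description}
\item[\textup{(a)}] every randomized strategy wins against $\alpha$ with probability $0$\textup;
\item[\textup{(b)}] the difference $n-h(n)-\KP(a_0\ldots a_{n-1})$ is not bounded from above.
\end{description}
\end{theorem}

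For $h=0$ we get the answer to the question of~\cite{msu}.

\begin{corollary}
There is a Kolmogorov--Loveland random sequence that is not Martin-L\"of random.
\end{corollary}

We choose $\alpha$ at random subject to infinitely many conditions $H_m(\alpha)=v_m$, where the $H_m$ are checksums with disjoint zones. Each condition is computed from a finite advice that is much shorter than the order of the checksum. This makes $\alpha$ compressible.

Two kinds of behavior are harmless. If a strategy reads the entire zone of $H_m$ before we choose $v_m$, we can select a value that brings it no profit on average. If the set of positions that it reads is blind for $H_m$, it hardly notices the condition at all. The danger is a strategy that skips the zone of $H_m$ and returns there only after observing that some \emph{later} condition is satisfied. Later conditions have tiny probability, so such a return cannot be foreseen by looking at the uniform measure.

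Here Theorem~\ref{th:dichotomy} helps. We place the zones so that, with small exceptions, the strategy reads the zone completely outside $G$ and stays blind inside $G$. The event $G$ is the same for all zones. Hence a strategy that skips one zone also skips all the later ones, and it never sees a reason to return.

The next three subsections contain the proof of Theorem~\ref{th:main}.

\subsection{The construction}\label{subsec:construction}

Let $S_1,S_2,\ldots$ be an effective list of all randomized strategies in which each of them appears infinitely often. We use the subscript $e$ for the objects related to $S_e$: these are $d_e$, $E_e$, $\beta_e$ and the event $G_e$ of Theorem~\ref{th:dichotomy}.

Fix also pairwise disjoint, uniformly decidable, infinite sets $N_{p,c}$, for $p\ge1$ and $c\ge4$, such that $N_{p,c}$ consists of powers of two greater than $2c+1$. All cut points are taken from these sets. (This matters only in Section~\ref{sec:wall}.)

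At stage $m=1,2,\ldots$ we define a checksum $H_m$ of order $c_m\ge m$ with zone $I_m$, a value $v_m$, and a time $t_m$, in such a way that
\[
I_m\subset(t_{m-1},t_m),\qquad\text{where }t_0=0.
\]
So the zones are disjoint, and no strategy touches $I_{m+1},I_{m+2},\ldots$ during its first $t_m$ steps. We use the notation
\[
U_m=\{H_m=v_m\},\qquad
\varphi_m=\frac{\mathbf 1_{U_m}}{\lambda(U_m)},\qquad
\kappa_m=\prod_{l<m}\frac1{\lambda(U_l)},\qquad
\delta_m=\frac{8^{-m}}{\kappa_m}.
\]
Note that $\kappa_m$ and $\delta_m$ are known before stage $m$ starts. The stage has four steps.

\medskip
\emph{Step 1: the advice.} Apply Theorem~\ref{th:dichotomy} to $S_1,\ldots,S_m$ and take the termwise union of the resulting arrays. We get an array $J_0,J_1,\ldots$ such that
\begin{equation}\label{eq:array}
\lambda(G_e\setminus E_e(J_i))\le\delta_m\quad\text{for all $e\le m$ and all $i$.}
\end{equation}
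Choose rational numbers $q_1,\ldots,q_m$ with $\beta_e<q_e<\beta_e+\delta_m$. Let $p_m$ be a positive integer that encodes $m$, the results of the previous stages, a program for this array, and the numbers $q_e$. This step is not effective.

Steps 2 and 3 are performed by one fixed algorithm $\mathcal A$. Its input is a pair $(p,c)$, where $p$ is treated as an advice and $c\ge4$ is the desired order. We describe its work for $p=p_m$. For other values of $p$ it follows the same instructions, but may never halt.

\medskip
\emph{Step 2: the zone.} For each $i$ we form a candidate checksum of order $c$. Let $b_0$ be the least element of $N_{p,c}$ greater than $i$ and $t_{m-1}$. Let $b_{u+1}$ be the least element of $N_{p,c}$ greater than $b_u$ and all the elements of $J_{b_u}$. Then every piece contains a term of the array. The algorithm searches for a candidate, with zone $I$, and for a time $t>\max I$ such that
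\begin{equation}\label{eq:search}
\lambda(E_e(I,t))<q_e\quad\text{for all $e\le m$.}
\end{equation}

The search succeeds for every $c$. Indeed, the zones of the candidates form an array. Apply Proposition~\ref{prop:thinning} to it for $S_1$, then to the resulting subsequence for $S_2$, and so on up to $S_m$. Every remaining zone satisfies~\eqref{eq:search} for all sufficiently large $t$. The candidate and the time found by the search become $H_m$ and~$t_m$.

\medskip
\emph{Step 3: the value.} For $e\le m$, look at the set of positions read by $S_e$ during the first $t_m$ steps, and consider two events:
\begin{itemize}
\item $R_{e,m}$: this set contains $I_m$;
\item $F_{e,m}$: this set does not contain $I_m$, but it is not blind for $H_m$.
\end{itemize}
Let $w_{e,m}$ be equal to $\varphi_m$ on $R_{e,m}$ and to $1$ elsewhere. On $R_{e,m}$ the strategy has seen all the bits that determine $\varphi_m$. So $w_{e,m}$ is a function of the history of $S_e$ at time $t_m$. Put
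\begin{align*}
\Phi_m&=\sum_{e\le m}2^{-e}\int d_e(t_m)\,w_{e,e}\,w_{e,e+1}\cdots w_{e,m}\,d\lambda,\\
\Psi_m&=\Phi_m+2^m\sum_{e\le m}\int_{F_{e,m}}\varphi_1\cdots\varphi_m\,d\lambda.
\end{align*}
For each possible value of $v_m$ these are rational numbers that the algorithm can compute. It chooses the first value that minimizes $\Psi_m$, and outputs the checksum, the time and this value.

\medskip
\emph{Step 4: the order.} Let $t(c)$ be the time returned by $\mathcal A(p_m,c)$. This is a computable function defined for all $c\ge4$. There are infinitely many $c$ with $h(t(c))\le c/2$. Otherwise we would have $h(t(c))>c/2$ for all $c$ starting from some $c^*\ge4$, and the function
\[
g(n)=\max\bigl(\{0\}\cup\{\lfloor c/2\rfloor : c^*\le c\le n,\ t(c)\le n\}\bigr)
\]
would show that $h$ is not slow. We fix $c_m$ such that
\begin{equation}\label{eq:order}
c_m\ge m,\qquad c_m\ge4p_m,\qquad h(t(c_m))\le c_m/2,
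\end{equation}
and take the output of $\mathcal A(p_m,c_m)$ as the result of the stage.

\subsection{Why the sequence is compressible}

Let $\alpha$ satisfy all the conditions $H_m(\alpha)=v_m$. By Proposition~\ref{prop:checksum}, at most $2^{t_m-c_m}$ strings of length $t_m$ satisfy the $m$th condition. Their list can be computed from $p_m$ and $c_m$. We describe the prefix of $\alpha$ by self-delimiting codes for $p_m$ and $c_m$, followed by its number in the list, written with $t_m-c_m$ bits. Using~\eqref{eq:order}, we get
\[
\KP(a_0\ldots a_{t_m-1})\le t_m-c_m+O(\log c_m)\le t_m-h(t_m)-c_m/2+O(\log c_m).
\]
The hidden constants do not depend on $m$, and $c_m\to\infty$. So every such $\alpha$ satisfies~(b).

\subsection{Why no strategy wins}

Let $\mu$ be the following measure on pairs $(\alpha,\omega)$. The bits of $\alpha$ in each zone $I_m$ are chosen uniformly among the assignments with $H_m=v_m$, independently for different zones. All other bits of $\alpha$, and all bits of $\omega$, are independent fair bits. For events that depend only on the positions smaller than $t_m$, the measure $\mu$ has density $\varphi_1\cdots\varphi_m$ with respect to $\lambda$. It remains to show that $\mu$-almost every $\alpha$ satisfies~(a).

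Since the zones are disjoint, for every cylinder $Q$ with domain $D$ we have
\begin{equation}\label{eq:ratio}
\mu(Q)=\lambda(Q)\prod_{l\ge1} r_l,\qquad\text{where }r_l=\frac{\lambda(U_l\cnd Q)}{\lambda(U_l)}.
\end{equation}
All but finitely many factors are equal to $1$. We need three facts about them:
\begin{itemize}
\item always $r_l\le1/\lambda(U_l)$;
\item if $D$ contains $I_l$, then $r_l$ is the value of $\varphi_l$ on $Q$;
\item if $D$ is blind for $H_l$, then $r_l\le1+2^{-l}$, by Proposition~\ref{prop:checksum}.
\end{itemize}
Note that $\prod_{l\ge1}(1+2^{-l})<3$.

Let $B_{e,l}$ be the event ``the set of all positions ever read by $S_e$ is blind for $H_l$''. For $e\le m$, let $Z_{e,m}$ be the complement of
\[
R_{e,m}\ \cup\ \bigcap_{l\ge m}B_{e,l}.
\]
So outside $Z_{e,m}$ the strategy either reads the $m$th zone in time, or stays blind for this checksum and all the later ones. We show that this exceptional event is small, first for $\lambda$ and then for~$\mu$.

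\begin{lemma}\label{lem:uniform}
$\lambda(Z_{e,m})\le4\delta_m$ for all $e\le m$.
\end{lemma}

\begin{proof}
Let $l\ge m$. Each piece of $H_l$ contains a term of the array used at stage $l$. By~\eqref{eq:array}, the probability that $G_e$ holds and this piece is read completely is at most $\delta_l$. Outside $B_{e,l}$ more than half of the pieces are read completely, so Markov's inequality gives $\lambda(G_e\setminus B_{e,l})\le2\delta_l$. Since $\delta_{l+1}\le\delta_l/8$, we get
\[
\lambda\Bigl(\bigcap_{l\ge m}B_{e,l}\Bigr)\ge\beta_e-2\sum_{l\ge m}\delta_l\ge\beta_e-3\delta_m.
\]
On the other hand, \eqref{eq:search} says that $\lambda(R_{e,m})>1-\beta_e-\delta_m$. These two events are disjoint, so their union has measure at least $1-4\delta_m$.
\end{proof}

\begin{lemma}\label{lem:potential}
$\Psi_m\le3$ for all $m$. In particular, $\Phi_m\le3$ and $\mu(F_{e,m})\le3\cdot2^{-m}$.
\end{lemma}

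\begin{proof}
Suppose that in Step 3 the value is chosen at random, $v$ having probability $\lambda(H_m=v)$. Then the average of $\varphi_m$ equals $1$ at every point, and the same is true for $w_{e,m}$. Nothing else in the definition of $\Psi_m$ depends on this choice. So the average of $\Phi_m$ is
\[
\sum_{e\le m}2^{-e}\int d_e(t_m)\,w_{e,e}\cdots w_{e,m-1}\,d\lambda=\Phi_{m-1}+2^{-m},
\]
where $\Phi_0=0$. Here we used~\eqref{eq:fair} to replace $t_m$ by $t_{m-1}$ in the terms with $e<m$. In the term with $e=m$ the product is empty and the integral equals~$1$.

Next, $F_{e,m}\subset Z_{e,m}$ and $\varphi_1\cdots\varphi_{m-1}\le\kappa_m$. By Lemma~\ref{lem:uniform}, the average of $\Psi_m-\Phi_m$ is at most
\[
2^m\cdot m\cdot\kappa_m\cdot4\delta_m=4m\cdot4^{-m}\le2\cdot2^{-m}.
\]
The minimum does not exceed the average, so $\Phi_m\le\Psi_m\le\Phi_{m-1}+3\cdot2^{-m}$. By induction, $\Psi_m\le3(1-2^{-m})$. Finally, the integral over $F_{e,m}$ in the definition of $\Psi_m$ is equal to $\mu(F_{e,m})$.
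\end{proof}

\begin{lemma}\label{lem:exception}
$\mu(Z_{e,m})\le6\cdot2^{-m}$ for all $e\le m$.
\end{lemma}

\begin{proof}
Let $L=Z_{e,m}\setminus F_{e,m}$. Call a set of positions \emph{safe} if it is blind for every $H_l$ with $l\ge m$. The later zones are untouched at time $t_m$. Therefore $L$ is the following event: the set of positions read by $S_e$ is safe at time $t_m$, but stops being safe at some later step.

Consider the step $s$ when this happens. The position named at step $s$ is determined by the first $s$ bits of $\omega$ and by the bits of $\alpha$ read \emph{before} this step. The positions of these earlier bits form a safe set. Hence $L$ is a countable disjoint union of cylinders with safe domains. For each such cylinder $Q$, formula~\eqref{eq:ratio} gives $\mu(Q)\le3\kappa_m\lambda(Q)$. Summing and using Lemma~\ref{lem:uniform}, we get
\[
\mu(L)\le3\kappa_m\cdot4\delta_m=12\cdot8^{-m}\le3\cdot2^{-m}.
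\]
It remains to add the bound for $\mu(F_{e,m})$ from Lemma~\ref{lem:potential}.
\end{proof}

\begin{lemma}\label{lem:capital}
For every $e$, the $\mu$-probability that $d_e(t)\to\infty$ is at most $12\cdot2^{-e}$.
\end{lemma}

\begin{proof}
Let $A$ be the complement of $\bigcup_{l\ge e}Z_{e,l}$. By Lemma~\ref{lem:exception}, $\mu(A)\ge1-12\cdot2^{-e}$.

Take $m\ge e$, and let $Q$ be the cylinder of a history of $S_e$ at time $t_m$ such that $Q$ intersects $A$. We estimate the factors in~\eqref{eq:ratio}. Those with $l<e$ have product at most $\kappa_e$, and those with $l>m$ are equal to $1$. Let $e\le l\le m$. The history determines whether $R_{e,l}$ holds. If it does, then $r_l=w_{e,l}$ on $Q$. If it does not, then $B_{e,l}$ holds at the points of $Q\cap A$, so the domain of $Q$ is blind for $H_l$. In this case $r_l\le1+2^{-l}$ and $w_{e,l}=1$. Altogether,
\[
\mu(Q)\le3\kappa_e\int_Q w_{e,e}\cdots w_{e,m}\,d\lambda.
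\]
The capital $d_e(t_m)$ is constant on $Q$. Multiplying by it and summing over all such $Q$, we get
\[
\int_A d_e(t_m)\,d\mu\le3\kappa_e\cdot2^e\Phi_m\le9\kappa_e2^e.
\]
This bound does not depend on $m$. By Fatou's lemma, $\liminf_m d_e(t_m)$ is finite $\mu$-almost everywhere on~$A$.
\end{proof}

Every strategy appears in the list with arbitrarily large numbers $e$. So its capital tends to infinity with $\mu$-probability $0$. By Proposition~\ref{prop:savings}, every randomized strategy wins with $\mu$-probability $0$. There are countably many strategies, and $\omega$ is uniform and independent of $\alpha$ under $\mu$. By Fubini's theorem, $\mu$-almost every $\alpha$ satisfies~(a). Also, $\mu$-almost every $\alpha$ satisfies all the conditions $H_m(\alpha)=v_m$, and hence~(b). This completes the proof of Theorem~\ref{th:main}.\qed

\begin{remark}
It is known~\cite{mmnrs} that if a Kolmogorov--Loveland random sequence is computably split into two infinite parts, then at least one part is Martin-L\"of random. For $\mu$-almost every $\alpha$ both parts are. Indeed, let $D$ be a decidable set with infinite complement. The strategy that reads exactly $D$ has skipping probability $1$, so $D$ is blind for all but finitely many $H_m$ (see the proof of Lemma~\ref{lem:uniform}). By~\eqref{eq:ratio}, the distribution of $\alpha|_D$ has bounded density with respect to the uniform one.
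\end{remark}

\section{Wall's theorem fails for Kolmogorov--Loveland randomness}\label{sec:wall}

Wall~\cite{wall} proved that a normal number remains normal when multiplied by a non-zero rational number. As explained in~\cite{ks}, this follows from the description of normality as incompressibility. The same argument works for Martin-L\"of randomness. Let us call a real number Kolmogorov--Loveland random if its binary expansion has this property.

\begin{theorem}\label{th:wall}
There is a Kolmogorov--Loveland random real $x\in(0,1)$ such that $x/3$ is not Kolmogorov--Loveland random. Moreover, the strategy that wins against $x/3$ reads the positions in an order that does not depend on the sequence.
\end{theorem}

\begin{proof}
Let $x=0.a_0a_1\ldots$, where $\alpha=a_0a_1\ldots$ is the sequence constructed above for $h=0$. It is not eventually periodic, so $x$ is irrational. Let $x/3=0.y_0y_1\ldots$ We show that a checksum of $\alpha$ can be recovered from the digits of $x/3$ that follow its cut points. Different runs of $\mathcal A$ use different cut points, so a strategy can wait for each run as long as needed.

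For even $b$, let $\rho_b\in\{0,1,2\}$ be the remainder of $\lfloor2^{b+1}x\rfloor=\sum_{i\le b}a_i2^{b-i}$ modulo $3$. Then $\rho_b\equiv\sum_{i\le b}(-1)^ia_i$. So for a checksum with even cut points we have
\begin{equation}\label{eq:remainders}
H(\alpha)=\sum_{u=0}^{n-1}(\rho_{b_{u+1}}-\rho_{b_u})\,\vec u.
\end{equation}
On the other hand,
\[
0.y_{b+1}y_{b+2}\ldots=\frac{\rho_b+0.a_{b+1}a_{b+2}\ldots}{3},
\]
so $\rho_b$ says which third of $[0,1]$ contains the left-hand side. Call $(b,2b]$ the \emph{window} of $b$. The digits $y_i$ in this window determine $\rho_b$, except for two \emph{ambiguous} strings, the $b$-bit prefixes of $1/3$ and $2/3$. For a uniformly random string in the window, each of the three values is obtained unambiguously with probability at most~$1/3$.

Suppose that $\mathcal A(p,c)$ halts and returns a checksum and a value $v$. The cut points are distinct powers of two, so their windows are disjoint. Let $W_{p,c}$ be the set of all assignments of bits to these windows for which either some window is ambiguous, or the remainders obtained from the windows give the value $v$ in~\eqref{eq:remainders}. The first case has probability at most $\sum_u2\cdot2^{-b_u}\le4\cdot2^{-b_0}\le3^{-c}$, since $b_0\ge2c+2$. The second one has probability at most $3^{-c}$, since the right-hand side of~\eqref{eq:remainders} is a linear map from $\mathbb F_3^{n+1}$ onto $\mathbb F_3^c$. So $W_{p,c}$ contains at most a fraction $2\cdot3^{-c}$ of all assignments.

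The strategy opens an account of size $2^{-p-c}$ for each pair $(p,c)$ and runs $\mathcal A$ on all the pairs in parallel. When $\mathcal A(p,c)$ halts, it bets the corresponding account on $W_{p,c}$. The sets $N_{p,c}$ are disjoint and consist of powers of two, so the required positions are still unread. For the pair $(p_m,c_m)$ the bet succeeds against $y_0y_1\ldots$, and the account becomes at least $2^{-p_m-1}(3/2)^{c_m}$. This tends to infinity by~\eqref{eq:order}.
\end{proof}

The $n$-bit prefix of $x$ determines the $n$-bit prefix of $x/3$, and the latter leaves at most three possibilities for the former. So their complexities differ by $O(1)$, and we get the following consequence.

\begin{corollary}
There are two sequences whose $n$-bit prefixes have the same prefix complexity up to $O(1)$, such that one of them is Kolmogorov--Loveland random and the other is not.
\end{corollary}

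\section{How compressible can an unpredictable sequence be?}\label{sec:gap}

\subsection{A lower bound for complexity}

In Theorem~\ref{th:main} the function $h$ has to be slow. We now show that this restriction is necessary.

\begin{theorem}\label{th:lower}
Let $\alpha=a_0a_1\ldots$ be Kolmogorov--Loveland random, and let $g\colon\mathbb N\to\mathbb N$ be computable, non-decreasing and unbounded. Then
\[
\KP(a_0\ldots a_{n-1})>n-g(n)\quad\text{for all sufficiently large $n$.}
\]
\end{theorem}

\begin{proof}
Assume the contrary. The plan is to find a computable sequence of disjoint blocks such that $\alpha$ is compressible on infinitely many of them, and to color each block by one additional bit of $\alpha$. If both colors occur infinitely often among the compressible blocks, the blocks of one color tell us when to bet on the blocks of the other. If not, compressibility of a block predicts its color.

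Let $n_0=0$, and let $n_{i+1}$ be the least number greater than $n_i$ with $g(n_{i+1})\ge n_i+2i+1$. Consider the strings of length $n_{i+2}$ that have a prefix $z$ with $\KP(z)\le|z|-g(n_{i+1})$. Since $\sum_z2^{-\KP(z)}\le1$, they form at most a fraction $2^{-g(n_{i+1})}$ of all strings of this length. Delete their first $n_i+1$ bits. We get a set $W_i$ of assignments to the \emph{block} $D_i=(n_i,n_{i+2})$. It contains at most a fraction $4^{-i}$ of all assignments and can be enumerated given~$i$.

Call $i$ a \emph{hit} if $\alpha|_{D_i}\in W_i$. If $n_{i+1}<n\le n_{i+2}$ and $\KP(a_0\ldots a_{n-1})\le n-g(n)$, then $i$ is a hit. So there are infinitely many hits. Choose a parity for which there are infinitely many, and from now on consider only indices of this parity. Then the intervals $[n_i,n_{i+2})$ are disjoint. The \emph{color} of $i$ is the bit $a_{n_i}$; its position lies outside all the blocks.

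\emph{Case 1: all but finitely many hits have the same color $b$.} The strategy reads the blocks one after another with zero stakes, and at the same time enumerates the sets $W_i$. Each time it discovers a new hit $i$, it stakes half of its capital on $a_{n_i}=b$. It makes infinitely many such bets and loses only finitely many of them, so it wins.

\emph{Case 2: there are infinitely many hits of each color.} For a hit $i$, let $s(i)$ be the number of steps after which $\alpha|_{D_i}$ appears in the enumeration of $W_i$. Call a hit $j$ \emph{early} if $s(j)\le s(i)$ for all hits $i>j$. For every $k$, a hit $j\ge k$ with the smallest $s(j)$ is early. So there are infinitely many early hits, and infinitely many of them have the same color~$b$.

The strategy reads the colors, and the blocks of color $1-b$, with zero stakes whenever it needs them. It deals with the indices $j$ of color $b$ in increasing order, using an account of size $2^{-j-1}$ for $j$. First it searches for a hit $i>j$ of color $1-b$; such a hit exists and can be found without reading any block of color $b$. Then it bets the account on the part of $W_j$ enumerated during $s(i)$ steps. If $j$ is an early hit, this bet succeeds and the account becomes at least $2^{-j-1}4^j$. So the strategy wins.

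In both cases we get a contradiction.
\end{proof}

\subsection{The exact size of the gap}

\begin{theorem}\label{th:exact}
For a non-decreasing function $h\colon\mathbb N\to\mathbb N$ the following properties are equivalent\textup:
\begin{description}
\item[\textup{(a)}] for every Kolmogorov--Loveland random sequence $a_0a_1\ldots$ there is a constant $C$ such that $\KP(a_0\ldots a_{n-1})\ge n-h(n)-C$ for all $n$\textup;
\item[\textup{(b)}] $h$ has a computable non-decreasing unbounded lower bound.
\end{description}
\end{theorem}

\begin{proof}
Theorem~\ref{th:lower} shows that (b) implies (a). If (b) is false, then $h$ is slow, and Theorem~\ref{th:main} gives a counterexample to~(a).
\end{proof}

\section{Discussion}\label{sec:discussion}

Separation results were known for weaker gamblers. Shen~\cite{shen} showed that Kolmogorov--Loveland \emph{selection rules} do not characterize Martin-L\"of randomness. Developing an idea of van Lambalgen, he used a measure with slightly biased bits that is singular with respect to the uniform one. We also obtain our sequence as a typical point of an auxiliary measure. However, a computable singular measure is detected by a betting strategy, and our measure is not computable.

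Kastermans and Lempp~\cite{kl} proved the separation for betting strategies whose order of reading does not depend on the sequence; see Bienvenu, H\"olzl, Kr\"aling and Merkle~\cite{bhkm} for further results of this kind. Controlling a weighted sum of expected capitals, and paying for non-computable advice by a large saving in complexity, are standard tools in these arguments. What we add for adaptive strategies is Theorem~\ref{th:dichotomy} and its use in Lemmas~\ref{lem:uniform} and~\ref{lem:exception}. For a fixed order of reading, the two cases of the dichotomy correspond to the classical distinction between hypersimple sets and other enumerable sets with infinite complement. The repeated thinning in Step 2 is the argument behind Dekker's theorem that the intersection of two hypersimple sets is hypersimple~\cite{dekker}.

The closest work on adaptive strategies known to us is due to Petrovi\'c. He proved that two gamblers suffice to characterize Martin-L\"of randomness if they may bet on general clopen sets instead of individual bits~\cite{petrovic-pair}. He also proved that no finite set of Kolmogorov--Loveland strategies can guarantee a prescribed large capital on every effectively open set of sufficiently small measure~\cite{petrovic-game}. That result deals with one open set at a time and does not give the separation. The idea of hiding a small set from such strategies by means of modular sums of bits is already used there. Functions that stay almost uniform when many input bits are known are also familiar as extractors for bit-fixing sources~\cite{chor,kamp-zuckerman}, and Proposition~\ref{prop:checksum} is a simple statement of this type. Randomized gamblers that read from left to right were studied in~\cite{buss-minnes,bds}.

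In the other direction, Muchnik~\cite{msu} showed that some strategy wins if, for a computable non-decreasing unbounded $g$, one can save $g(n)$ bits on \emph{all} long prefixes. For savings on \emph{infinitely many} prefixes, the best result known to us is that of Merkle, Miller, Nies, Reimann and Stephan~\cite{mmnrs}: Kolmogorov--Loveland random sequences have effective dimension $1$, that is, their prefixes have complexity $n-o(n)$. Theorem~\ref{th:lower} strengthens both statements. Case 2 of its proof is the splitting argument of these papers. The new point is that the splitting is determined by bits of the sequence itself, so that Case 1 can be won too.

The advice in Step 1 is not computable, and we made no attempt to minimize its power. Also, the proof of Theorem~\ref{th:wall} uses the local nature of division by $3$, which a change of base does not have. This leaves two natural questions.

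\begin{question}
Is there a Kolmogorov--Loveland random sequence that is not Martin-L\"of random and is computable with an oracle for the halting problem?
\end{question}

\begin{question}
Does Kolmogorov--Loveland randomness of a real number depend on the base, as normality does?
\end{question}

\end{document}
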